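# The zero-point expansion of the Levy–Lieb functional for all densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gori-Giorgi, Vignale and Seidl predicted that the first correction to the strong-interaction limit of density functional theory is a harmonic zero-point energy. This was known only for two particles on a line, for a restricted class of densities. We prove it for every particle number, every dimension and every density of finite kinetic energy, for bosons and fermions, and for pure and mixed states. We also show that the remainder $O(\varepsilon^{3/4})$ in the formal expansion fails in general.

## 1. The problem and the results

Let $N\ge2$, $d\ge1$, $n=dN$, and write $X=(x_1,\dots,x_N)\in\mathbb R^n$. The interaction is
$$c(X)=\sum_{i<j}w(|x_i-x_j|).$$
We assume that $w\in C^2(0,\infty)$ is nonnegative and nonincreasing, that $w(0)=w(0^+)=+\infty$, and that $w',w''$ are bounded on $[a,\infty)$ for each $a>0$. The main example is the Coulomb interaction $w(t)=1/t$.

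For $0\le f\in L^1$, put $J(f)=\int|\nabla\sqrt f|^2$, with $J(f)=\infty$ if $\sqrt f\notin H^1$. Fix a probability density $\rho$ on $\mathbb R^d$ with $J(\rho)<\infty$. This condition is necessary for $\rho$ to come from a state of finite kinetic energy. Let $\Pi(\rho)$ be the weakly compact set of probability measures on $\mathbb R^n$ whose $N$ marginals all equal $\rho$.

The Levy–Lieb functional is
$$F^\varepsilon(\rho)=\inf\Big\{\int \frac\varepsilon2|\nabla\Psi|^2+c|\Psi|^2\;:\;\Psi\in H^1(\mathbb R^n;(\mathbb C^q)^{\otimes N}),\ |\Psi|^2\in\Pi(\rho)\Big\}.$$
Here $q\ge1$ is the number of spin states, and $\Psi$ is required to be antisymmetric (fermions) or symmetric (bosons). One may also allow mixed states. All results below hold for each of these versions.

As $\varepsilon\to0$, $F^\varepsilon(\rho)$ tends to the transport cost
$$F_{OT}(\rho)=\min_{\gamma\in\Pi(\rho)}\int c\,d\gamma .$$
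Let $\Pi_0(\rho)$ be the set of minimizers. Let $u$ be the bounded semiconcave Kantorovich potential of Proposition 3 below, and set
$$V(X)=c(X)-\sum_i u(x_i)\ge0 .$$
For $\gamma\in\Pi_0(\rho)$, the Alexandrov Hessian $D^2V$ exists and is nonnegative $\gamma$-a.e. Define
$$\mathcal Z(\gamma)=\frac12\int\operatorname{tr}\sqrt{D^2V}\,d\gamma,\qquad F_{ZPO}(\rho)=\inf_{\gamma\in\Pi_0(\rho)}\mathcal Z(\gamma).$$
The zero-point oscillation conjecture of [GVS], as formulated in [CDS], is
$$F^\varepsilon(\rho)=F_{OT}(\rho)+\sqrt\varepsilon\,F_{ZPO}(\rho)+O(\varepsilon^{3/4}).$$

### Previous results

For the Coulomb interaction, the following were known.

* The limit $F^\varepsilon\to F_{OT}$ was proved by Cotar, Friesecke and Klüppelberg [CFK1, CFK2], Bindini and De Pascale [BD], and Lewin [L].
* Lewin [L] proved $F^\varepsilon\le F_{OT}+C_\rho\sqrt\varepsilon$ for mixed states and small $\varepsilon$, with a nonsharp constant.
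* Colombo, Di Marino and Stra [CDS] proved the sharp lower bound at order $\sqrt\varepsilon$, assuming that $V$ is $C^2$ near its zero set. They proved the matching upper bound when $d=1$, $N=2$, $\rho$ is positive and $C^1$, and $u''\in L^\infty$. The last assumption is essentially a heavy-tail condition on $\rho$.

The paper [CDS] lists general densities, higher dimensions and antisymmetry as open. One obstacle is the lack of a structure theory for optimal plans when $d\ge2$ and $N\ge3$. The recent analogous expansion for entropic regularization [NPPT] also assumes a regular duality gap whose zero set is a manifold.

### New results

Put $h=\varepsilon^{1/4}$ and, for densities $f\in\Pi(\rho)$,
$$E_h(f)=\frac{h^2}{2}J(f)+h^{-2}\int Vf .$$

**Theorem 1.** *For all $N,d,q,w,\rho$ as above, $F_{ZPO}(\rho)$ is finite and attained, and*
$$F^\varepsilon(\rho)=F_{OT}(\rho)+\sqrt\varepsilon\,F_{ZPO}(\rho)+o(\sqrt\varepsilon).$$
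*More precisely:*

**(a)** *Suppose $h_k\to0$, $f_k\in\Pi(\rho)$, $f_k\rightharpoonup\gamma$ and $\liminf E_{h_k}(f_k)<\infty$. Then $\gamma\in\Pi_0(\rho)$ and $\mathcal Z(\gamma)\le\liminf E_{h_k}(f_k)$.*

**(b)** *For every symmetric $\gamma\in\Pi_0(\rho)$ we have $\mathcal Z(\gamma)<\infty$, and there are real, scalar, antisymmetric $\Psi_\varepsilon\in H^1$ with $\Psi_\varepsilon^2\in\Pi(\rho)$, $\Psi_\varepsilon^2\rightharpoonup\gamma$ and*
$$\int\frac\varepsilon2|\nabla\Psi_\varepsilon|^2+c\Psi_\varepsilon^2=F_{OT}(\rho)+\sqrt\varepsilon\,\mathcal Z(\gamma)+o(\sqrt\varepsilon).$$

**(c)** *Consider states that minimize $F^\varepsilon(\rho)$ up to $o(\sqrt\varepsilon)$. Every weak limit point of their position densities minimizes $\mathcal Z$ on $\Pi_0(\rho)$. Their kinetic energy, including the factor $\varepsilon/2$, is $\frac12\sqrt\varepsilon F_{ZPO}+o(\sqrt\varepsilon)$. Their interaction energy is $F_{OT}+\frac12\sqrt\varepsilon F_{ZPO}+o(\sqrt\varepsilon)$.*

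So the conjectured coefficient is always correct. The conjectured remainder is not.

**Theorem 2.** *Let $N=2$, $d=1$, $w(t)=1/t$ and $\rho(x)=\cos^2(\pi x/2)\mathbf 1_{[-1,1]}(x)$. There is $c_0>0$ such that, for all small $\varepsilon$,*
$$F^\varepsilon(\rho)\ge F_{OT}(\rho)+\sqrt\varepsilon\,F_{ZPO}(\rho)+c_0\,\varepsilon^{2/3}.$$

### Method

We start from the idea that Gangbo and Oliker [GO] used for the reflector problem. When a cost blows up on the diagonal, an exchange argument keeps optimal plans uniformly away from the diagonal, and the potential is then semiconcave. The multi-marginal version is due to Buttazzo, Champion and De Pascale [BCD]. Separation and semiconcavity are the only structural facts needed for Theorem 1.

As in [GVS, CDS], we perturb an optimal plan by local oscillator ground states. Three further steps turn this into an admissible state.

1. The Metropolis acceptance rule [M], applied to each particle separately, preserves the marginals exactly.
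2. A stability estimate shows that the smoothing of [BD], applied below the oscillator length, preserves the sharp kinetic energy.
3. A contraction argument inserts fermionic nodes without changing the marginals.

### Conventions

The norm $\|\cdot\|$ of a measure is its total variation, and $0/0=0$. We use the standard fact that $J(f)<\infty$ if and only if $f\in W^{1,1}$ and $\int|\nabla f|^2/f<\infty$, in which case $J(f)=\frac14\int|\nabla f|^2/f$. By Cauchy–Schwarz,
$$\|\nabla f\|_1\le2\sqrt{\|f\|_1J(f)},\qquad J\Big(\int f_t\,d\mu(t)\Big)\le\int J(f_t)\,d\mu(t)\tag{1}$$
for positive measures $\mu$. Also $J(|\Psi|^2)\le\int|\nabla\Psi|^2$. Hence every pure or mixed state with position density $f\in\Pi(\rho)$ has energy at least
$$F_{OT}(\rho)+h^2E_h(f).\tag{2}$$

## 2. Separation and the effective potential

Let $D_a=\{X:|x_i-x_j|\ge a\text{ for all }i\ne j\}$. The next proposition is known [BCD]. We include the short proof, which follows the exchange argument of [GO].

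**Proposition 3.** *The value $F_{OT}(\rho)$ is finite, and there is $\alpha>0$ such that every $\gamma\in\Pi_0(\rho)$ is supported in $D_\alpha$. There is a bounded, Lipschitz, semiconcave function $u$ with $\sum_i u(x_i)\le c(X)$ everywhere and $N\int u\rho=F_{OT}(\rho)$.*

*Proof.* Choose $\beta>0$ with $N^2\sup_x\int_{B(x,\beta)}\rho<1$. Then choose $\alpha<\beta$ with $w(\alpha)>2(N-1)w(\beta)$. Let $\tilde w\le w$ be $C^2$, nonincreasing, constant near $0$, and equal to $w$ on $[\alpha,\infty)$. The corresponding cost $\tilde c$ is bounded, as are its first two derivatives.

For a bounded continuous cost, the dual problem is attained and there is no duality gap [K, Proposition 2.6 and Theorem 2.21]. So there are $\rho$-integrable $u_i$ with $\sum u_i(x_i)\le\tilde c(X)$ and $\sum\int u_i\rho=\min_{\Pi(\rho)}\int\tilde c\,d\gamma$. Successively replace each $u_i$ by
$$x\mapsto\inf\Big\{\tilde c(X)-\sum_{j\ne i}u_j(x_j):x_i=x\Big\}.$$
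This keeps the constraint and does not decrease $u_i$. By the bounds on $\tilde c$, the new functions are bounded, Lipschitz and semiconcave. By symmetry, $u=\frac1N\sum u_i$ is also an optimal potential for $\tilde c$.

Let $\gamma$ be optimal for $\tilde c$. Then $\tilde c(X)=\sum u(x_i)$ on $\operatorname{spt}\gamma$. Suppose some $X\in\operatorname{spt}\gamma$ has two coordinates closer than $\alpha$, say $x_1$ and $x_2$. By the choice of $\beta$, there is $Y\in\operatorname{spt}\gamma$ with $|y_j-x_i|\ge\beta$ for all $i,j$. Exchanging $x_1$ and $y_1$ cannot decrease $\tilde c(X)+\tilde c(Y)$. Therefore
$$w(\alpha)\le\sum_{j\ge2}\big(\tilde w(|y_1-x_j|)+\tilde w(|x_1-y_j|)\big)\le2(N-1)w(\beta),$$
a contradiction. So $\operatorname{spt}\gamma\subset D_\alpha$, where $\tilde c=c$. Since $\tilde c\le c$, the two problems have the same value and the same minimizers. ∎

In particular, a plan $\gamma\in\Pi(\rho)$ is optimal exactly when it is concentrated on $\{V=0\}$.

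By Alexandrov's theorem, for a.e. $x$,
$$u(x+v)=u(x)+\nabla u(x)\cdot v+\tfrac12D^2u(x)v\cdot v+o(|v|^2).\tag{3}$$
If the $x_i$ are distinct and all satisfy (3), then $V$ has a second-order expansion at $X$, with Hessian
$$H(X)=D^2c(X)-\operatorname{diag}\big(D^2u(x_1),\dots,D^2u(x_N)\big).$$
If also $V(X)=0$, then $\nabla V(X)=0$ and $H(X)\ge0$, and we put $\omega(X)=\frac12\operatorname{tr}\sqrt{H(X)}$. Since $\rho$ is absolutely continuous, this applies $\gamma$-a.e. for every $\gamma\in\Pi_0(\rho)$.

**Good sets.** Given $\eta>0$, the theorems of Egorov and Lusin give a compact set $K\subset\mathbb R^d$ such that

* $\int_{K^c}\rho<\eta$;
* (3) holds uniformly for $x\in K$;
* $D^2u|_K$ is continuous.

The point $x+v$ in (3) need not lie in $K$. The set $\Sigma=K^N\cap\{V=0\}$ is compact and contains no collisions. The functions $H$ and $\omega$ are continuous on $\Sigma$, and $\gamma(\Sigma^c)\le N\eta$ for all $\gamma\in\Pi_0(\rho)$. Moreover,
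$$V(X+v)=\tfrac12H(X)v\cdot v+o(|v|^2)\quad\text{uniformly for }X\in\Sigma.\tag{4}$$

**The harmonic oscillator.** For any symmetric matrix $H\ge0$,
$$\inf_{\|\varphi\|_2=1}\ \frac12\int|\nabla\varphi|^2+(H\xi\cdot\xi)\varphi^2\,d\xi=\frac12\operatorname{tr}\sqrt H.\tag{5}$$
The infimum is unchanged if $\varphi$ is required to be even and in $C_c^\infty$. For the lower bound, expand $\int|\nabla\varphi+\varphi\sqrt H\xi|^2\ge0$. For the upper bound, cut off $\exp(-\frac12(\sqrt H+tI)\xi\cdot\xi)$ and let $t\downarrow0$.

## 3. The lower bound

We prove Theorem 1(a). Pass to a subsequence along which $E_{h_k}(f_k)$ converges to its lower limit. Then $\int Vf_k\to0$. Since $V$ is nonnegative and lower semicontinuous, $\gamma\in\Pi_0(\rho)$.

Fix $L,M,\eta>0$ and the good sets $K,\Sigma$ for $\eta$. Let $g:\mathbb R^n\to[0,M]$ be a continuous extension of $\min(\omega,M)|_\Sigma$. Define
$$\lambda_h(X)=\inf\Big\{\int\tfrac12|\nabla\varphi|^2+h^{-2}V(X+h\xi)\varphi^2\,d\xi:\ \varphi\in H_0^1(B_{2L}),\ \|\varphi\|_2=1\Big\}.$$

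**Claim.** For small $h$, we have $\lambda_h\ge g\mathbf 1_{K^N}-\eta$ everywhere.

Suppose not. Since $\lambda_h\ge0$, there are a sequence $h\to0$ and points $X_h\to X$ in $K^N$ with $\lambda_h(X_h)<g(X_h)-\eta$. If $V(X)>0$, lower semicontinuity gives $\lambda_h(X_h)\to\infty$, which is impossible. Hence $X\in\Sigma$.

By the properties of $K$, locally uniformly in $\xi$,
$$0\le h^{-2}V(X_h+h\xi)=a_h+b_h\cdot\xi+\tfrac12H(X)\xi\cdot\xi+o(1),$$
with $a_h\ge0$ and $b_h\in\mathbb R^n$. For each fixed $R$, it follows that $R|b_h|\le a_h+CR^2+1$ for small $h$.

If $a_h\to\infty$ along a subsequence, then $b_h=o(a_h)$ along it. The rescaled potentials then tend to infinity uniformly on $B_{2L}$, which is again impossible.

So $a_h$ and $b_h$ are bounded. Along a subsequence, the rescaled potentials converge locally uniformly to a nonnegative quadratic polynomial with Hessian $H(X)$. Such a polynomial is at least $\frac12H(X)(\xi-\xi_0)\cdot(\xi-\xi_0)$ for some $\xi_0$. By (5), $\liminf\lambda_h(X_h)\ge\omega(X)\ge g(X)$. This contradiction proves the claim.

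We now use IMS localization. Take $\zeta\in C_c^\infty(B_1)$ with $\int\zeta^2=1$, and put
$$\psi_Z(X)=(Lh)^{-n/2}\zeta\big((X-Z)/(Lh)\big)\sqrt{f(X)} .$$
For every $X\in B(Z,Lh)$, the support of $\psi_Z$ lies in $B(X,2Lh)$. The claim therefore gives
$$\int\frac{h^2}2|\nabla\psi_Z|^2+h^{-2}V\psi_Z^2\ \ge\ \int(g\mathbf 1_{K^N}-\eta)\psi_Z^2 .$$
Integrate in $Z$. The cross term in the gradient vanishes because $\int\zeta\nabla\zeta=0$. For $f\in\Pi(\rho)$ we obtain
$$E_h(f)+\frac{\|\nabla\zeta\|_2^2}{2L^2}\ge\int gf-MN\eta-\eta .$$
Apply this to $f_k$, and use $f_k\rightharpoonup\gamma$ and $\gamma(\Sigma^c)\le N\eta$:
$$\lim_k E_{h_k}(f_k)\ge\int\min(\omega,M)\,d\gamma-2MN\eta-\eta-\frac{\|\nabla\zeta\|_2^2}{2L^2}.$$
Let $\eta\to0$, and then $L,M\to\infty$. ∎

## 4. Inserting nodes without changing marginals

Fix a unit vector $e\in\mathbb R^d$ and put
$$\Delta(X)=\min_{i<j}|e\cdot(x_i-x_j)| .$$

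**Lemma 4.** *Let $f$ be a symmetric probability density with $J(f)+\int f\Delta^{-2}<\infty$. Then there is a real antisymmetric $\Psi\in H^1$ with $\Psi^2=f$ and $\int|\nabla\Psi|^2=J(f)$.*

*Proof.* Let $S=\prod_{i<j}\operatorname{sgn}(e\cdot(x_i-x_j))$ and $S_t=S\min(1,\Delta/t)$. The function $S_t$ is Lipschitz and antisymmetric, and $|\nabla S_t|\le\sqrt2\,\Delta^{-1}\mathbf 1_{\{\Delta<t\}}$ a.e. By dominated convergence, as $t\to0$, $S_t\sqrt f$ converges in $H^1$ to $\Psi=S\sqrt f$, and $\nabla\Psi=S\nabla\sqrt f$. ∎

**Lemma 5.** *Let $p_1,\dots,p_N$ be probability densities on $\mathbb R^d$ with $\Lambda^2:=\sum_iJ(p_i)<\infty$. There is a probability density $G$ on $\mathbb R^n$ with marginals $p_1,\dots,p_N$ such that*
$$J(G)+\int G\Delta^{-2}\le C_N\Lambda^2 .$$
*If the $p_i$ depend measurably on a parameter, so does $G$.*

*Proof.* Let $p=p_1\otimes\dots\otimes p_N$. Write $\mathbb E$ for integration against $p$, and $\mathbb E_i$ for integration against $\bigotimes_{j\ne i}p_j$ with $x_i$ fixed. Under $p_i$, the variable $e\cdot x$ has a density bounded by $\frac12\|\nabla p_i\|_1\le\Lambda$.

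Set
$$\ell=\frac1{12N^3\Lambda},\qquad k(X)=\prod_{i<j}\min\Big\{1,\Big(\frac{|e\cdot(x_i-x_j)|}{\ell}-1\Big)_+\Big\},\qquad m=1-k^2 .$$
Then $0\le m\le1$, and $m=0$ unless $|e\cdot(x_j-x_l)|\le2\ell$ for some pair $j\neq l$. Each pair contains a variable integrated by $\mathbb E_i$. Hence, everywhere,
$$\mathbb E_im\le\binom N2\,4\ell\Lambda\le\frac1{6N}.$$

On bounded continuous functions, consider the affine map
$$TB=1+\sum_i\mathbb E_i(mB)-(N-1)\mathbb E(mB).$$
Its linear part has norm at most $(2N-1)/(6N)\le1/3$. So the iterates $T^j1$ take values in $[\frac12,\frac32]$ and converge uniformly to a fixed point.

Only the $i$-th summand of $TB$ depends on $x_i$. The Lipschitz constants in that variable therefore satisfy
$$\operatorname{Lip}_i(TB)\le\operatorname{Lip}_i(m)\|B\|_\infty+\frac{\operatorname{Lip}_i(B)}{6N}.$$
Consequently the fixed point $B$ has Lipschitz constant at most $C_N/\ell$.

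Applying $\mathbb E_i$ to $B=TB$ gives $\mathbb E_iB=1+\mathbb E_i(mB)$, that is, $\mathbb E_i(k^2B)=1$. Thus $G=k^2Bp$ has marginals $p_i$. It vanishes on $\{\Delta\le\ell\}$, so $\int G\Delta^{-2}\le\ell^{-2}$. From $\sqrt G=k\sqrt B\sqrt p$ and $J(p)=\Lambda^2$ we get $J(G)\le C_N(\Lambda^2+\ell^{-2})$. Measurability follows from the explicit iteration. ∎

## 5. Smoothing with sharp kinetic energy

The next lemma smooths a possibly singular plan $Q$. Its kinetic energy is controlled by any density $P$ close to $Q$ in total variation. The density $P$ need not have the correct marginals, and $\sqrt{J(P)}$ enters with constant exactly one.

**Lemma 6.** *Let $Q\in\Pi(\rho)$ be supported in $D_{3\alpha/4}$, and let $0<r\le\alpha/16$. Let $P\ge0$ satisfy $\int P\le1$ and $J(P)<\infty$. Put*
$$\tau=\|Q-P\|+r\|\nabla\rho\|_1+Q(\{\Delta\le5r\}).$$
*There is a density $f\in\Pi(\rho)$, obtained from $Q$ by moving each particle a distance at most $2r$, such that $\int f\Delta^{-2}<\infty$ and*
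$$\int Vf\le\int V\,dQ+Cr^2,\tag{6}$$
$$\sqrt{J(f)}\le\sqrt{J(P)}+C+Cr^{-1}\tau^{1/4}.\tag{7}$$
*The constant $C$ depends only on $N,d,w,\rho,\alpha$.*

*Proof.* **Construction.** Fix a probability density $\theta=\chi^4$ on $\mathbb R^d$, with $\chi\in C_c^\infty(B_1)$ even. Then $\int|\nabla\theta/\theta|^4\theta<\infty$. Put $\theta_r=r^{-d}\theta(\cdot/r)$, $\Theta_r=\theta_r^{\otimes N}$ and $\rho_r=\rho*\theta_r$. As in [BD], wherever $\rho_r>0$ define the probability densities
$$p_z(x)=\frac{\rho(x)\theta_r(x-z)}{\rho_r(z)},\qquad p_Z=p_{z_1}\otimes\dots\otimes p_{z_N}.$$
If $\Delta(Z)>3r$, let $G_Z=p_Z$. Otherwise let $G_Z$ be the coupling of $p_{z_1},\dots,p_{z_N}$ given by Lemma 5.

Draw $Y$ with law $Q$. Add an independent vector with density $\Theta_r$ to obtain $Z$, whose density is $Q_r=Q*\Theta_r$. Then draw $X$ with density $G_Z$. Let $f$ be the density of $X$.

Each pair $(z_i,x_i)$ has density $\rho_r(z)p_z(x)=\rho(x)\theta_r(x-z)$. Thus $x_i$ has density $\rho$, and $(x_i-z_i)/r$ has density $\theta$. In particular $f\in\Pi(\rho)$ and $|x_i-y_i|\le2r$.

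**Potential energy.** This step follows [L]. The segments $[Y,Z]$ and $[Z,X]$ lie in $D_{\alpha/2}$, where $c$ has bounded first and second derivatives. We have $\mathbb E[Z-Y\mid Y]=0$. Since $\theta$ is even,
$$\mathbb E\big|\mathbb E[x_i-z_i\mid Z]\big|=\int\Big|\int(x-z)\theta_r(x-z)\big(\rho(x)-\rho(z)\big)dx\Big|dz\le r^2\|\nabla\rho\|_1 .$$
Taylor expansion at $Y$ and at $Z$ gives $\mathbb E\,c(X)\le\mathbb E\,c(Y)+Cr^2$. As $f$ and $Q$ have the same marginals, this is (6).

**Kinetic energy: notation.** We have $\nabla_Xp_Z=p_Z\,(U+s/r)$, where
$$U(X)=\Big(\frac{\nabla\rho}{\rho}(x_i)\Big)_{i},\qquad s(Z,X)=\Big(\frac{\nabla\theta}{\theta}\Big(\frac{x_i-z_i}r\Big)\Big)_{i}.$$
Consider three densities in the variables $(Z,X)$:
$$a_0=Q_r(Z)p_Z(X),\qquad a=a_0\mathbf 1_{\{\Delta(Z)>3r\}},\qquad b=(P*\Theta_r)(Z)\,\Theta_r(X-Z).$$
Under $a_0$, the pair $(z_i,x_i)$ again has density $\rho(x)\theta_r(x-z)$. Hence
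$$\iint a_0|U|^2=4NJ(\rho),\qquad\iint(a_0+b)|s|^4\le C,\qquad\|a_0-a\|_1\le Q(\{\Delta\le5r\})\le\tau.\tag{8}$$

Replace the factors $p_{z_i}$ in $a_0$ by $\theta_r(\cdot-z_i)$, one at a time. The $L^1$ error of each replacement is
$$\iint\theta_r(x-z)|\rho(x)-\rho_r(z)|\,dx\,dz\le2r\|\nabla\rho\|_1 .$$
Then replace $Q$ by $P$, with error at most $\|Q-P\|$. Together with (8), this gives
$$\|a-b\|_1\le C\tau.\tag{9}$$

Write $f=f_1+f_2$, where $f_1=\int a\,dZ$ and $f_2=\int_{\{\Delta(Z)\le3r\}}Q_r(Z)G_Z\,dZ$.

**The part near the nodes.** By (1), Lemma 5, (8) and Cauchy–Schwarz,
$$J(f_2)+\int f_2\Delta^{-2}\le C\iint(a_0-a)|U+s/r|^2\le C+Cr^{-2}\tau^{1/2}.\tag{10}$$
Also $f_1=0$ on $\{\Delta<r\}$. Hence $\int f\Delta^{-2}<\infty$.

**The main part.** For a vector field $v(Z,X)$, define
$$[v]_a^2=\int\frac{|\int av\,dZ|^2}{\int a\,dZ}\,dX=\sup_{W=W(X)}\iint\big(2v\cdot W-|W|^2\big)a ,$$
and define $[v]_b$ likewise. The quantity $[v]_a$ is the $L^2(a)$ norm of the conditional mean of $v$ given $X$. It is therefore a seminorm, bounded by $\|v\|_{L^2(a)}$. If $|v|\le M$, the maximizing $W$ also satisfies $|W|\le M$, and so
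$$[v]_a^2\le[v]_b^2+3M^2\|a-b\|_1 .$$

Apply this to $v=s\mathbf 1_{\{|s|\le M\}}$. By (8), $s-v$ has norm at most $C/M$ in both $L^2(a)$ and $L^2(b)$. Using (9) and choosing $M=\tau^{-1/4}$, we obtain
$$[s]_a\le[s]_b+C/M+CM\tau^{1/2}\le[s]_b+C\tau^{1/4}.\tag{11}$$

The density $\int b\,dZ=P*\Theta_r*\Theta_r$ has gradient $r^{-1}\int bs\,dZ$. By (1),
$$[s]_b=2r\sqrt{J(P*\Theta_r*\Theta_r)}\le2r\sqrt{J(P)} .$$
On the other hand, $\nabla f_1=f_1U+r^{-1}\int as\,dZ$, and both terms are integrable by (8). Therefore
$$2\sqrt{J(f_1)}\le2\sqrt{NJ(\rho)}+r^{-1}[s]_a\le2\sqrt{J(P)}+C+Cr^{-1}\tau^{1/4}.$$
Combining this with (10) and $J(f)\le J(f_1)+J(f_2)$ proves (7). ∎

## 6. The upper bound

We prove Theorem 1(b). Let $\gamma\in\Pi_0(\rho)$ be symmetric. Since $\gamma$ is supported in $D_\alpha$, Fubini's theorem gives a unit vector $e$ with $\gamma(\{\Delta=0\})=0$. Fix $\delta\in(0,1)$, and take the good sets $K,\Sigma$ for $\eta=\delta^8$. In Steps 1–4, $\delta$ is fixed and $o(1)$ refers to $h\to0$. Constants $C$ do not depend on $\delta$ or $h$.

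**Step 1: finitely many oscillators.** By (5), compactness of $\Sigma$ and continuity of $H$ on $\Sigma$, there are a finite Borel partition $\{A_k\}$ of $\Sigma$ and even functions $\varphi_k\in C_c^\infty(\mathbb R^n)$ with $\|\varphi_k\|_2=1$ such that
$$\frac12\int|\nabla\varphi_k|^2+(H(X)\xi\cdot\xi)\varphi_k^2\,d\xi\le\omega(X)+\delta\qquad(X\in A_k).\tag{12}$$
Set
$$P_h=\sum_k\int_{A_k}h^{-n}\varphi_k\big((\cdot-X)/h\big)^2\,d\gamma(X).$$
By (1),
$$h^2J(P_h)\le\sum_k\gamma(A_k)\int|\nabla\varphi_k|^2.\tag{13}$$

**Step 2: exact marginals by the Metropolis rule.** Let $\rho_{k,i}\le\rho$ be the density of the $i$-th marginal of $\gamma|_{A_k}$. Draw $X$ with law $\gamma$. If $X\notin\Sigma$, put $Y=X$. If $X\in A_k$, draw $\xi$ with density $\varphi_k^2$, independently of the position of $X$ in $A_k$. For each $i$ separately, accept the move $y_i=x_i+h\xi_i$ with probability
$$\min\Big\{1,\frac{\rho_{k,i}(x_i+h\xi_i)}{\rho_{k,i}(x_i)}\Big\},$$
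and otherwise put $y_i=x_i$. Let $Q^h$ be the law of $Y$.

To compute its marginals, write $g=\rho_{k,i}$. For a fixed displacement $v=h\xi_i$, the contribution of $A_k$ to the law of $y_i$ has density
$$g(y)+\min\{g(y-v),g(y)\}-\min\{g(y+v),g(y)\}.$$
The law of $v$ is symmetric under $v\mapsto-v$, so the last two terms cancel on averaging. Hence $Q^h\in\Pi(\rho)$.

The probability that some move is rejected is at most
$$\sum_{k,i}\int\|\rho_{k,i}(\cdot+h\xi_i)-\rho_{k,i}\|_1\,\varphi_k(\xi)^2\,d\xi .$$
This is $o(1)$, by continuity of translations in $L^1$. If every move were accepted, the part of the law of $Y$ coming from $\Sigma$ would be $P_h$. Thus
$$\|Q^h-P_h\|\le N\delta^8+o(1).\tag{14}$$

Also $|Y-X|=O(h)$ uniformly. So $Q^h$ is supported in $D_{3\alpha/4}$ for small $h$. Since $\gamma(\{\Delta=0\})=0$,
$$Q^h(\{\Delta\le5\delta h\})=o(1).\tag{15}$$

**Step 3: potential energy.** On the event $X\notin\Sigma$, we have $V(Y)=V(X)=0$ almost surely. On the event $X\in\Sigma$, we have $Y=X+h\xi'$, where $\xi'$ is uniformly bounded and equals $\xi$ outside an event of probability $o(1)$. By (4),
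$$h^{-2}\int V\,dQ^h=\frac12\sum_k\int_{A_k}\int(H(X)\xi\cdot\xi)\varphi_k^2\,d\xi\,d\gamma(X)+o(1).$$
Together with (12) and (13), this gives
$$\frac{h^2}2J(P_h)+h^{-2}\int V\,dQ^h\le\int_\Sigma\omega\,d\gamma+\delta+o(1).\tag{16}$$

**Step 4: smoothing.** Apply Lemma 6 to $Q^h$ and $P_h$ with $r=\delta h$. By (14) and (15), $\tau\le N\delta^8+o(1)$. The resulting density $f_h\in\Pi(\rho)$ satisfies
$$h\sqrt{J(f_h)}\le h\sqrt{J(P_h)}+C\delta+o(1),\qquad h^{-2}\int Vf_h\le h^{-2}\int V\,dQ^h+C\delta^2 .$$
Use $(s+t)^2\le(1+\delta)s^2+(1+\delta^{-1})t^2$ and (16) to get
$$\limsup_{h\to0}E_h(f_h)\le(1+\delta)\int_\Sigma\omega\,d\gamma+C\delta.\tag{17}$$
All displacements are $O(h)$, so $f_h\rightharpoonup\gamma$.

Average $f_h$ over permutations of the particles. This does not increase $E_h$. It preserves the marginals, the limit $\gamma$, and the finiteness of $\int f_h\Delta^{-2}$.

**Step 5: conclusion.** The right side of (17) is finite because $\omega$ is bounded on $\Sigma$. Part (a) then shows that $\mathcal Z(\gamma)<\infty$.

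Now let $\delta=\delta(h)\to0$ sufficiently slowly. We obtain symmetric densities $f_h\in\Pi(\rho)$ with $f_h\rightharpoonup\gamma$, $\int f_h\Delta^{-2}<\infty$ and $\limsup E_h(f_h)\le\mathcal Z(\gamma)$. By (a), $E_h(f_h)\to\mathcal Z(\gamma)$. Lemma 4 supplies the antisymmetric wave functions. This proves (b).

### The expansion and part (c)

The functions $\Psi_\varepsilon$ and $|\Psi_\varepsilon|$ from (b), multiplied by a fixed symmetric unit spin vector, are admissible for fermions and bosons respectively. Symmetrizing an optimal plan does not change $\mathcal Z$. Hence, for every version of the functional,
$$\limsup_{\varepsilon\to0}\frac{F^\varepsilon-F_{OT}}{\sqrt\varepsilon}\le F_{ZPO}<\infty .$$

Conversely, take states that minimize up to $o(\sqrt\varepsilon)$. Every sequence $\varepsilon\to0$ has a subsequence along which their position densities converge weakly to some $\gamma$. By (2) and (a), $\gamma\in\Pi_0(\rho)$ and, along this subsequence,
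$$F_{ZPO}\le\mathcal Z(\gamma)\le\liminf\frac{F^\varepsilon-F_{OT}}{\sqrt\varepsilon}\le F_{ZPO}.$$
This proves the expansion, the attainment of $F_{ZPO}$, and the first assertion of (c).

Let $\sqrt\varepsilon\,T_\varepsilon$ be the kinetic energy of these states. Using them as trial states for $F^{t\varepsilon}$, with $t>0$ fixed, gives
$$(t-1)T_\varepsilon\ge(\sqrt t-1)F_{ZPO}-o(1).$$
Letting $t\downarrow1$ and $t\uparrow1$ shows that $T_\varepsilon\to F_{ZPO}/2$. The statement about the interaction energy follows by subtraction. Theorem 1 is proved. ∎

## 7. Proof of Theorem 2

In this example $u$ has a kink at $0$. We show that the kink costs at least a constant times $\varepsilon^{2/3}$, while the harmonic lower bound elsewhere loses only $O(\varepsilon^{7/10})$. Notation introduced in this section is local to it.

**The potential.** Let $R$ be the distribution function of $\rho$. On $\Omega=(-1,0)\times(0,1)$ use the coordinates $a=R(x)$ and $b=R(y)-\frac12$, both in $(0,\frac12)$. Put
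$$p=b-a,\qquad\sigma=\sigma(x)=\min(a,\tfrac12-a).$$
The symbols $\nabla$ and $\operatorname{div}$ always refer to $(x,y)$.

By the solution of the one-dimensional Coulomb problem [CFK1, CDD], the plan $\gamma$ that puts the measure $da$ on the curve $\{p=0\}$ and on its mirror image under $x\leftrightarrow y$ is optimal. Thus $V=0$ on this curve, and
$$u'(x)=-u'(y)=(y-x)^{-2}$$
almost everywhere along it. Since $u$ is Lipschitz, it is smooth and increasing on $(-1,0)$, and smooth and decreasing on $(0,1)$. Integrating the mixed derivative of $c$ gives, on $\Omega$,
$$V=\int_a^b\!\!\int_a^{b'}k(a',b')\,da'\,db',\qquad k=\frac{2}{(y-x)^3\rho(x)\rho(y)} .$$
In particular, at fixed $a$, $V$ increases with $|p|$ on each side of the curve.

For our density, $\rho(x)\asymp a^{2/3}$ and $\rho(y)\asymp(\frac12-b)^{2/3}$. Also $y-x\ge\frac12+p$, since $\rho\le1$. On the square $|a'-a|,|b'-a|\le\sigma/2$, the logarithmic derivatives of $\rho(x)$, $\rho(y)$ and $y-x$ with respect to $a',b'$ are $O(1/\sigma)$.

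Let $k_0(a)=k(a,a)$, and let $v(a)$ be the value of $\nabla p=(-\rho(x),\rho(y))$ on the curve. The preceding bounds give
$$k_0\asymp\sigma^{-2/3},\qquad|v|\asymp1,\qquad|k_0'|/k_0+|v'|\le C/\sigma .$$
For $|p|\le\sigma/2$ they also give
$$V\ge\tfrac12k_0p^2\big(1-C_0|p|/\sigma\big),\qquad\nabla p=v+O(|p|/\sigma).\tag{18}$$
On the curve, $D^2V=k_0\,v\otimes v$. With $\mu=\sqrt{k_0}\,|v|\asymp\sigma^{-1/3}$, we therefore have
$$F_{ZPO}\le\mathcal Z(\gamma)=\int_0^{1/2}\mu\,da.\tag{19}$$

Put $A=C_0+2$. By (18) and monotonicity in $|p|$,
$$V\ge C^{-1}\sigma^{4/3}\quad\text{on }\Omega\cap\{|p|\ge\sigma/A\}.\tag{20}$$
Letting $b\downarrow0$ gives $V(x,0)\ge C^{-1}\sigma(x)^{4/3}$ for $-1<x<0$.

Suppose $x,y\in(-1,1)$ have the same sign and $|y|<|x|$. The sign of $u'$ shows that the derivative of $V$ in $|y|$ is at least $|x-y|^{-2}\ge1$. Hence
$$V(x,y)\ge V(x,0)+|y|.\tag{21}$$
Since $|y|\ge\sigma(y)$ for $y\in(-1,0)$, it follows that
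$$V(x,y)\ge C^{-1}\big(\sigma(x)^{4/3}+\sigma(y)^{4/3}\big)\quad\text{on }(-1,0)^2.\tag{22}$$

**The bulk.** Let $\sigma_0=B\varepsilon^{3/10}$, where the constant $B$ is chosen below, and put $\zeta=\min\{1,(\sigma/\sigma_0-1)_+\}$. On $\Omega$ define
$$W=\zeta\sqrt{k_0}\;p\,\big(1-A|p|/\sigma\big)_+\,\frac v{|v|}.$$
Extend $W$ by reflection to the mirror image of $\Omega$, and by zero elsewhere. It is Lipschitz and compactly supported. It vanishes outside the set $\mathcal R$ consisting of $\Omega\cap\{\sigma>\sigma_0,\ |p|<\sigma/A\}$ and its mirror image.

On $\mathcal R\cap\Omega$, the bounds above and $|\zeta'|\le2/\sigma$ give
$$\operatorname{div}W=\zeta\mu+O(\sigma^{-4/3}|p|),\qquad V-\tfrac12|W|^2\ge C^{-1}\sigma^{-5/3}|p|^3 .$$
Minimizing over $|p|$ yields
$$V-\tfrac12|W|^2+\tfrac12\sqrt\varepsilon\operatorname{div}W\ge\tfrac12\sqrt\varepsilon\,\zeta\mu-C\varepsilon^{3/4}\sigma^{-7/6}.\tag{23}$$
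Let $g(x)$ be the right side of (23) when $x\in(-1,0)$ and $\sigma(x)>\sigma_0$, and let $g(x)=0$ otherwise. On $(-1,0)$ we have $g\le CB^{-5/3}\sigma^{4/3}\mathbf 1_{\{\sigma>\sigma_0\}}$. By (20) and (22), we can fix $B$ so large that
$$\tfrac12V(x,y)\ge g(x)+g(y)\quad\text{a.e. on }(-1,1)^2\setminus\mathcal R.\tag{24}$$

Let $f\in\Pi(\rho)$ with $\psi=\sqrt f\in H^1$. Expand $\int_{\mathcal R}|\sqrt\varepsilon\nabla\psi+W\psi|^2\ge0$ and integrate by parts:
$$\int_{\mathcal R}\frac\varepsilon2|\nabla\psi|^2\ge\int_{\mathcal R}\Big(\tfrac12\sqrt\varepsilon\operatorname{div}W-\tfrac12|W|^2\Big)\psi^2 .$$
With (23), (24) and the marginal constraint, this gives
$$\int\frac\varepsilon2|\nabla\psi|^2+V\psi^2\ge2\int g\rho+\frac12\int_{\mathcal R^c}\big(\varepsilon|\nabla\psi|^2+V\psi^2\big).\tag{25}$$
Since $\rho\,dx=da$, (19) gives
$$2\int g\rho\ge\sqrt\varepsilon F_{ZPO}-C\sqrt\varepsilon\,\sigma_0^{2/3}-C\varepsilon^{3/4}\sigma_0^{-1/6}\ge\sqrt\varepsilon F_{ZPO}-C\varepsilon^{7/10}.\tag{26}$$

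**The layer at the kink.** Let $t=\varepsilon^{1/3}$. On $\mathcal R$ we have $|x|,|y|\ge\sigma_0/2$. So for small $\varepsilon$ the strip $\{|y|\le t\}$ lies in $\mathcal R^c$.

In this strip, $V(x,y)\ge|y|$ whenever $x\in(-1,1)$ has the same sign as $y$. For $|x|>|y|$ this follows from (21). For $|x|\le|y|$ it follows from $V\ge t^{-1}-2\|u\|_\infty$.

Let $m_\pm(y)=\|\psi(\cdot,y)\|_{L^2(\{\pm x>0\})}$ and $y_\pm=\max(\pm y,0)$. Then
$$m_+^2+m_-^2=\rho,\qquad|m_+'|^2+|m_-'|^2\le\int|\partial_y\psi|^2dx .$$
Let $\lambda>0$ be the lowest Neumann eigenvalue of $-d^2/dz^2+z_+$ on $(-1,1)$. Rescaling by $y=tz$ and using $\varepsilon=t^3$, we obtain
$$\int_{\mathcal R^c}\big(\varepsilon|\nabla\psi|^2+V\psi^2\big)\ge\sum_\pm\int_{-t}^t\big(\varepsilon|m_\pm'|^2+y_\pm m_\pm^2\big)dy\ge\lambda t\int_{-t}^t\rho\ge\lambda\varepsilon^{2/3}$$
for small $\varepsilon$. Combining this with (2), (25) and (26),
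$$F^\varepsilon\ge F_{OT}+\sqrt\varepsilon F_{ZPO}+\tfrac\lambda2\varepsilon^{2/3}-C\varepsilon^{7/10}.$$
Since $7/10>2/3$, Theorem 2 follows. ∎
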